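# Counting Solutions to Conjunctive Queries of Bounded Adaptive Width in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of counting the answers to conjunctive queries of unbounded arity. We show that it is solvable in polynomial time whenever the adaptive width (equivalently, the submodular width) and the quantified star size of the queries are bounded. For quantifier-free queries of adaptive width $w$ the exponent is $O(w\log(w+1))$. On such classes polynomial time was not known even for the decision problem, and counting was not known to be fixed parameter tractable. Assuming $\mathrm{FPT}\ne\mathrm{W}[1]$, the two conditions characterize the tractable recursively enumerable classes of hypergraphs with distinguished free variables. This removes the arity bound from the dichotomy of Durand and Mengel. We also characterize fixed parameter tractability for all recursively enumerable classes of queries.

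## 1 Introduction

Evaluating a conjunctive query (CQ) is NP-hard, but it becomes easy when the hypergraph of the query decomposes well. The most general condition known to give polynomial time has been bounded fractional hypertree width [11]. Marx [16] showed that Boolean CQ is fixed parameter tractable under the weaker condition of bounded *submodular width*, which is equivalent to bounded *adaptive width*. These measures allow the decomposition to depend on the data, and they can be bounded when fractional hypertree width is not [15]. Whether such classes admit polynomial time algorithms has remained open.

Counting answers, the problem #CQ, raises two more difficulties. First, existential quantifiers make it hard even for acyclic queries [18]. Durand and Mengel [8] control them by the *quantified star size*. Their main theorem counts answers in polynomial time when this parameter and the generalized, or fractional, hypertree width are bounded. For bounded arity they obtain a complete dichotomy. It was refined by Chen and Mengel [5], who ask for the case of unbounded arity, and by Dell, Roth and Wellnitz [7]; see also [10].

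Second, algorithms based on submodular width cover the solutions by several overlapping decompositions, which does not suffice for counting. A counting variant of the width was introduced in [1], and it can be strictly larger [3].

The closest work is by Lanzinger [13], building on [12]. He shows that bounded adaptive width implies logarithmic fractional hypertree width, and hence quasipolynomial time. He obtains polynomial time, for decision and counting, if the incidence degeneracy or the independence number is also bounded. In general he leaves open even the fixed parameter tractability of counting. He also proves Marx's hardness theorem under $\mathrm{FPT}\ne\mathrm{W}[1]$ in place of the Exponential Time Hypothesis, and this is the only complexity assumption we use.

### Overview of the results

**Counting solutions to queries.** We give a deterministic algorithm that counts the answers of an instance $\Phi$ of adaptive width $w$ and quantified star size $\ell$ in time $\|\Phi\|^{p(w,\ell)}$, for a fixed polynomial $p$ (Theorem 4.1 and Lemma 5.1). It needs no decomposition as input, and its running time has no additional factor depending on the query. For Boolean and for quantifier-free queries the exponent is $O(w\log(w+1))$.

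**The tractable classes.** Assume $\mathrm{FPT}\ne\mathrm{W}[1]$. For every recursively enumerable class of hypergraphs with distinguished free variables, the following are equivalent (Theorem 5.3):

- #CQ is solvable in polynomial time;
- #CQ is fixed parameter tractable;
- adaptive width and quantified star size are bounded.

For classes of queries, fixed parameter tractability is characterized by the same condition on the cores (Corollary 5.4).

**Techniques.** We replace a separator by a *sweep*, a linearly ordered family of separators in which every solution finds one on which it has a short description. The linear order lets us assign each solution to its first such separator, so nothing is counted twice. Different solutions choose different separators, and a naive recursion meets quasipolynomially many subproblems. The main step is a potential function that prevents the descriptions of old separators from accumulating in any one subproblem.

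Several ingredients are known. We use fractional balanced separators as in [12, 13] and region growing as in [9, 14]. The nested intervals in Section 3 are a variant of Marx's rounding of fractional separators [16]. The inequality in Lemma 4.3(c) is of the kind used for worst-case optimal joins [17].

## 2 Preliminaries

**Conjunctive queries.** An instance $\Phi$ consists of a conjunctive query and a finite structure with domain $D$, whose relations are given as lists of tuples. Its size is $\|\Phi\|$. Its hypergraph $H=(V,E)$ has the variables as vertices and one edge for each atom, namely the set of its variables. Edges are nonempty and cover $V$. They may be repeated, which affects neither widths nor complexity.

We write $R_e$ for the set of assignments $e\to D$ that satisfy the atom of $e$. A *solution* is an assignment $V\to D$ satisfying all atoms. An *answer* is the restriction of a solution to the set $S$ of free variables. The pair $(H,S)$ is the *$S$-hypergraph* of $\Phi$.

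Problems restricted to a class are promise problems, and the parameter is the size of the query. Logarithms are binary, and all implied constants are absolute. For a weight function $f$ we write $f(X)=\sum_{x\in X}f(x)$.

**Hypergraph decompositions.** Two distinct vertices are adjacent if they share an edge. Paths, cliques, components and independent sets refer to this relation, and a single vertex is a path. An induced path meets every edge in at most two vertices. For $X\subseteq V$, let $E(X)$ be the set of edges meeting $X$, and let $\partial X$ be the set of neighbors of $X$ outside $X$. The edges of $H[X]$ are the nonempty sets $e\cap X$.

A *tree decomposition* is a tree with a bag of vertices at each node, such that every edge lies in a bag and the bags containing any one vertex form a subtree. Every clique lies in a bag. A *fractional independent set* is a function $\mu:V\to[0,1]$ with $\mu(e)\le1$ for all $e\in E$.

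The *adaptive width* $\operatorname{adw}(H)$ is the least $w$ such that every such $\mu$ admits a tree decomposition with $\mu(B)\le w$ for all bags $B$. It is at least $1$ for nonempty $H$, and it does not increase on passing to $H[X]$. It is at most the submodular width, which is at most the fractional hypertree width.

**Quantified star size.** Let $V_1,\dots,V_k$ be the components of $H-S$, and put $S_i=\partial V_i\subseteq S$. The *quantified star size*, or *$S$-star size*, is the largest size of an independent set contained in some $S_i$ [8]. The *contract* $H^\circ$ is obtained from $H[S]$ by adding every two-element subset of every $S_i$ as an edge [5].

We use two known results. The first is the fractional edge cover bound, in its dual form.

**Theorem 2.1** ([2, 11]). *If all $|R_e|\le N$, then the solutions have at most $N^\rho$ distinct restrictions to $X\subseteq V$, where $\rho$ is the maximum of $\mu(X)$ over all fractional independent sets $\mu$.*

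**Theorem 2.2** ([13], strengthening [16]). *Boolean CQ is $\mathrm{W}[1]$-hard on every recursively enumerable class of hypergraphs of unbounded submodular width. In particular, this holds for unbounded adaptive width.*

## 3 Sweeps

In this section we introduce the families of separators on which the algorithm is built. Let $m=|E|$ and $w=\operatorname{adw}(H)$.

**Definition 3.1.** A *sweep* of $H$ consists of a closed real interval $J_v$ for each vertex $v$, a set $T$ of $50m$ real *thresholds*, and positive weights $s(e)$ that are multiples of $1/m$. With
$$x(v)=\sum_{e\ni v}s(e),\qquad \nu(J)=\frac{|J\cap T|}{|T|},$$
we require:

- **(S1)** The intervals of adjacent vertices are nested.
- **(S2)** $\nu(J_v)\le x(v)$ for every $v$.
- **(S3)** Every real number lies in at most $\kappa:=12(\log m+2)$ distinct intervals $J_v$.

The *weight* of the sweep is $s(E)$, and its *cut* at $t\in T$ is $Z_t=\{v:t\in J_v\}$.

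A vertex is *left of $t$* if $J_v\subset(-\infty,t)$, and *right of $t$* if $J_v\subset(t,\infty)$. By (S1), a connected set that avoids $Z_t$ lies entirely on one side of $t$. A *left edge* is one containing a vertex left of $\max T$, and a *right edge* is one containing a vertex right of $\min T$. For $\omega:E\to\mathbb Q_{\ge0}$, the sweep is *$\omega$-balanced* if the left edges and the right edges each have $\omega$-weight at most $0.9\,\omega(E)$.

**Proposition 3.2.** *Given $H$ and $\omega\neq0$, one can compute in polynomial time an $\omega$-balanced sweep of weight $O(w\log(w+1))$.*

We may assume $\omega(E)=1$. The proof starts from a fractional separator.

**Lemma 3.3.** *One can compute in polynomial time positive multiples $s_0(e)$ of $1/m$ with $s_0(E)\le7w$ and the following property, where $x_0(v)=\sum_{e\ni v}s_0(e)$. For every vertex $z$, the edges reachable from $z$ by a path $P$ with $x_0(P)\le1/100$ have $\omega$-weight at most $7/8$.*

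*Proof.* For $K\ge1$, consider the linear program in nonnegative variables $s_0(e)$ and $\xi(e,e')$ that minimizes
$$s_0(E)+K\sum_{e,e'}\omega(e)\omega(e')\xi(e,e')$$
subject to $\xi(e,e')+x_0(P)\ge1$ for every path $P$ from a vertex of $e$ to a vertex of $e'$. Shortest paths provide a separation oracle, so it can be solved in polynomial time.

The dual maximizes the total weight of a family of such paths. The pair $(e,e')$ may carry weight at most $K\omega(e)\omega(e')$, and the weight $\mu(v)$ passing through each vertex $v$ must form a fractional independent set.

Take a tree decomposition whose bags have $\mu$-weight at most $w$, and assign each edge to a bag containing it. Some node has the property that each component of the tree without it receives $\omega$-weight at most $1/2$. The pairs assigned to a common component carry at most $K/2$. All other paths meet the bag of that node, so they carry at most $w$. The optimum is therefore at most $K/2+w$.

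Take the first $K\in\{1,2,4,\dots\}$ whose optimum is at most $3K/4$. Then $K<8w$, so $s_0(E)\le6w$. Any two edges reachable from $z$ as in the statement have $\xi(e,e')\ge49/50$. The square of the total weight of these edges is thus at most $\frac34\cdot\frac{50}{49}<(7/8)^2$. Finally, round each $s_0(e)$ up to a positive multiple of $1/m$. ◀

*Proof of Proposition 3.2.* Take $s_0,x_0$ from Lemma 3.3 and set
$$\varepsilon=\tfrac1{400},\quad k=\lceil16s_0(E)/\varepsilon\rceil,\quad n_0=\lceil\log_{1.01}(k+1)\rceil,\quad\eta=\varepsilon/n_0,\quad\delta=\eta/8.$$
Call $v$ *light* if $x_0(v)\le\delta$. In the graph on the light vertices, give each adjacent pair $uv$ the length $(x_0(u)+x_0(v))/2\le\delta$. Distances refer to this graph. In each edge $e$ that has a light vertex, fix one such vertex $v_e$, and put $\pi(X)=\omega(\{e:v_e\in X\})$.

*Clusters.* Choose a maximal set of light vertices, called centers, at pairwise distance more than $\varepsilon$.

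At most $k$ centers share their component with another center. Indeed, from each such center follow a shortest path toward another one, as far as possible within length $\varepsilon/4$. The resulting path is induced and has length at least $\varepsilon/8$, so the edges meeting it have $s_0$-weight at least $\varepsilon/16$. Two of these paths are at distance more than $\varepsilon/2$, so no edge meets both.

Process the centers in turn. For a center $z$, let $B_i$ be the set of remaining light vertices within distance $\varepsilon+i\eta$ of $z$. Choose the least $i\ge0$ with
$$\pi(B_{i+1}\setminus B_i)\le\bigl(\pi(B_i)+1/k\bigr)/100.$$
Then $i<n_0$, since otherwise $\pi(B_{n_0})+1/k>1.01^{n_0}/k\ge1+1/k$. Declare $B_i$ a cluster, discard $B_{i+1}\setminus B_i$, and remove both sets.

Every light vertex is eventually removed, and distinct clusters are at distance more than $\eta$. A center that is alone in its component discards nothing, so the discarded vertices have $\pi$-weight at most $1/50$. Since $2\varepsilon+\delta<1/100$, each cluster has $\pi$-weight at most $7/8$ by Lemma 3.3. We can therefore divide the clusters greedily into two groups whose unions $A,A'$ both have $\pi$-weight at most $7/8$.

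*Intervals.* For light $v$ put $f(v)=\min(\eta,\operatorname{dist}(v,A))$ and
$$I_v=[f(v)-x_0(v)/2,\ f(v)+x_0(v)/2].$$
For all other vertices put $I_v=[-\delta,\eta+\delta]$. The intervals of adjacent vertices intersect, and $|I_v|\le10x_0(v)$.

Let $r_v$ be the least number $2^j$, $j\in\mathbb Z$, that is at least $|I_v|$. Let $i_v=\lfloor\min I_v/r_v\rfloor$, so that $I_v\subseteq[i_vr_v,(i_v+2)r_v]$. Define
$$J_v=\begin{cases}[(i_v-4)r_v,\ (i_v+5)r_v]&\text{if $i_v$ is odd,}\\ [(i_v-5)r_v,\ (i_v+6)r_v]&\text{if $i_v$ is even.}\end{cases}$$

Let $u,v$ be adjacent and $p\in I_u\cap I_v$. If $r_u=r_v$, then $|i_u-i_v|\le1$, and $J_u,J_v$ are nested. If $r_v\le r_u/2$, then
$$J_v\subseteq[p-7r_v,\,p+6r_v]\subseteq[p-4r_u,\,p+3r_u]\subseteq J_u.$$
This proves (S1). There are at most $\log m+2$ values of $r_v$, and a point lies in at most $12$ intervals for each value. This proves (S3).

*Thresholds.* Let $T=\{\eta/4+i\eta/(100m):1\le i\le50m\}$. Since $|J_v|\le220x_0(v)$ and $x_0(v)\ge1/m$, we have $\nu(J_v)\le441x_0(v)/\eta$. So (S2) holds for $s=(441/\eta)s_0$, which has weight $O(w\log(w+1))$.

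Intervals of vertices that are not light contain $T$. If $v_e\in A$, then all light $v\in e$ have $f(v)\le\delta<\min T$, so $e$ is not a right edge. If $v_e\in A'$, they all have $f(v)\ge\eta-\delta>\max T$, so $e$ is not a left edge. Each of the two kinds of edges thus has weight at most $7/8+1/50<0.9$. ◀

## 4 The complexity of counting

In this section we prove the main theorem.

**Theorem 4.1.** *There is a deterministic algorithm that counts the answers of an instance $\Phi$ with $S$-hypergraph $(H,S)$ in time $\|\Phi\|^{O(w\log(w+1))}$, where $w=\max(\operatorname{adw}(H),\operatorname{adw}(H^\circ))$.*

The *generating polynomial* of a set of assignments $a:U\to D$ is $\sum_a\prod_{v\in U}X_{v,a(v)}$. An *extension oracle* for a set of assignments receives a partial assignment and returns a member extending it, if there is one. We first work with such an oracle, and remove it in Section 4.4.

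**Proposition 4.2.** *Consider an instance with $\operatorname{adw}(H)\le w$ in which $|V|$, $|E|$, $|D|$ and all $|R_e|$ are at most $N$, where $N\ge2$. Let $\mathcal M$ be the set of its solutions that satisfy some further constraints, each on a clique of $H$. Given an extension oracle for $\mathcal M$, one can construct in time $N^{O(w\log(w+1))}$ an arithmetic circuit over $\{+,-,\times\}$ for the generating polynomial of $\mathcal M$.*

We fix this setting until the end of Section 4.3, and assume $\mathcal M\ne\emptyset$. The further constraints enter only through the following *exchange property*. If $a,a'\in\mathcal M$ agree on $\partial U$, then the assignment equal to $a$ on $U$ and to $a'$ elsewhere is in $\mathcal M$. This holds because every clique meeting $U$ lies in $U\cup\partial U$.

### 4.1 The cost of a cut

Fix a sweep, and order $V$ by nonincreasing length of $J_v$, breaking ties in a fixed way. By (S1), the interval of a vertex is contained in those of its earlier neighbors.

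The *view* $\sigma_{t,a}$ of an assignment $a$ at a threshold $t$ gives $v$ the symbol $a(v)$ if $v\in Z_t$, and a new symbol $*$ otherwise. For an edge $e$, draw a uniform threshold and, independently, a uniform tuple of $R_e$. This gives a random view on $e$.

For $v\in e$ and $\sigma=\sigma_{t,a}$ with $a\in\mathcal M$, let $p_\sigma(e,v)$ be the probability that this random view agrees with $\sigma$ at $v$, given that it agrees at all earlier vertices of $e$. This probability is positive. Define the *cost*
$$c_{t,a}(e)=s(e)\left(\sum_{v\in e}\frac1{x(v)}\log\frac1{p_\sigma(e,v)}+\sum_J\frac1{\nu(J)}\right),$$
where $J$ ranges over the distinct intervals $J_v$, $v\in e$, that contain $t$. For $F\subseteq V$ put
$$\operatorname{wt}_F(\sigma)=\prod_{v\in F}\prod_{e\ni v}p_\sigma(e,v)^{s(e)/x(v)}.$$
Note that $\operatorname{wt}_F(\sigma_{t,a})\ge2^{-c_{t,a}(E(F))}$, and that the cost depends on $a$ only through $a|_{Z_t}$.

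**Lemma 4.3.**

*(a) There is an absolute constant $c_0\ge1$ such that, for every $a\in\mathcal M$ and uniform $t\in T$, we have $\mathbb E\,c_{t,a}(e)\le c_0s(e)\log N$.*

*(b) If $v\in Z_t$, then $c_{t,a}(E(\{v\}))\ge1$. Hence independent subsets of $Z_t$ have size at most $c_{t,a}(E)$.*

*(c) Fix $F\subseteq V$ and the symbols at all vertices outside $F$ that precede a neighbor in $F$. The distinct restrictions to $F$ of views having these symbols have total $\operatorname{wt}_F$ at most $1$.*

*Proof.* (a) The intervals of $e$ are nested, so at most $\kappa$ of them are distinct. The second sum in the cost thus has expectation at most $\kappa$.

Let $v_1,v_2,\dots$ be the vertices of $e$ in order. Put $\nu_0=1$ and $\nu_i=\nu(J_{v_i})$. Let $q_i$ be the probability that a uniform tuple of $R_e$ agrees with $a$ at $v_i$, given agreement at $v_1,\dots,v_{i-1}$.

If $\nu_i=0$, then $p_\sigma(e,v_i)=1$ for all $t$. Otherwise $p_\sigma(e,v_i)$ equals $q_i\nu_i/\nu_{i-1}$ with probability $\nu_i$, equals $1-\nu_i/\nu_{i-1}$ with probability $\nu_{i-1}-\nu_i$, and equals $1$ in the remaining cases. Using (S2) and $\ln(1+y)\le y$, we get
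$$\frac1{x(v_i)}\,\mathbb E\log\frac1{p_\sigma(e,v_i)}\le\log\frac1{q_i}+\log\frac{\nu_{i-1}}{\nu_i}+2\cdot\mathbf 1[\nu_i<\nu_{i-1}].$$
Summing over the $i$ with $\nu_i>0$ gives at most $\log|R_e|+\log|T|+2\kappa=O(\log N)$.

(b) The terms with $J=J_v$ contribute $x(v)/\nu(J_v)\ge1$. Nonadjacent vertices lie in disjoint sets of edges.

(c) Fix $v$ and the symbols of its earlier neighbors. Each $p_\sigma(e,v)$ is then a probability distribution on the symbol of $v$. The exponents $s(e)/x(v)$ sum to $1$. By the weighted inequality of arithmetic and geometric means, the factor of $v$ in $\operatorname{wt}_F$ sums to at most $1$ over all symbols. Now sum out the vertices of $F$ from last to first. ◀

### 4.2 A tree of sweeps

We build a rooted tree that depends only on $H$. Each inner node carries a sweep of the whole hypergraph $H$. Its thresholds are divided into $50$ *blocks* of $m$ consecutive ones, and for each block the node has a left and a right child.

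An edge *survives* the step to the left child if it has a vertex left of the last threshold of the block. It survives the step to the right child if it has a vertex right of the first threshold. If it survives both, its smallest interval lies strictly between these two thresholds, which can happen for only one block. Thus
$$\text{every edge survives at most 51 of the 100 steps from a node.}\tag{1}$$

Write $u\succeq z$ if $u$ is $z$ or a descendant of $z$, and $|zu|$ for their distance. Let $E_{z,u}$ be the set of edges surviving all steps from $z$ to $u$, with $E_{z,z}=E$.

The root $o$ gets the weights $\omega_o\equiv1/m$. A node $z$ is a leaf if $E_{o,z}=\emptyset$. Otherwise it gets an $\omega_z$-balanced sweep from Proposition 3.2, with weights $s_z$, and each child $z'$ gets
$$\omega_{z'}=1.1\cdot\omega_z\mathbf 1_{E_{z,z'}}+s_z.$$

Let $W=O(w\log(w+1))$ be the largest weight of a sweep used; note that $W\ge1$. By balance, $\omega_{z'}(E)\le0.99\,\omega_z(E)+W$. Hence $\omega_u(E)\le100W$ at every node. For a child $z'$ of $z$ and $u\succeq z'$, it follows that
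$$s_z(E_{z',u})\le100W\cdot1.1^{-|z'u|}.\tag{2}$$
In the same way $|E_{o,u}|/m\le100W\cdot1.1^{-|ou|}$. Since $\operatorname{adw}(H)\le m$, the tree has depth $O(\log N)$ and size $N^{O(1)}$. All weights have short encodings, so it can be built in polynomial time.

Put
$$L=\lceil40000\,c_0W\log N\rceil,\qquad h(y)=L^{0.05}y^{0.95}.$$
The function $h$ is increasing, concave and subadditive. Its concavity gives each separator that still matters a minimum charge, which will pay for describing its location.

**Definition 4.4.** Let $z_0=o,\dots,z_d=z$ be the path to a node $z$. A *position* at $z$ consists of an assignment $a\in\mathcal M$, sets $\tau_0,\dots,\tau_{d-1}$ and a vertex set $C$, subject to the following conditions.

- Each $\tau_j$ consists of one or two thresholds from the block of the step $z_jz_{j+1}$. Let $Y_j=\bigcup_{t\in\tau_j}Z_t$, taken in the sweep of $z_j$.
- $C$ is a component of $H-\bigcup_jY_j$.
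- $C$ is left of $\max\tau_j$ if that step goes to a left child, and right of $\min\tau_j$ otherwise.

The edges in $E(C)$ survive all these steps, so $z$ is an inner node. Put $c_j=\sum_{t\in\tau_j}c_{t,a}$, again in the sweep of $z_j$. For $u\succeq z$ define
$$\lambda_j(u)=h\bigl(c_j(E_{z_{j+1},u})\bigr),\qquad\Lambda(u)=\sum_{j<d}\lambda_j(u).$$
The *potential* of the position is
$$\Psi=\sum_{u\succeq z}\theta^{|zu|}\sum_{j<k<d}\lambda_j(u)\lambda_k(u),\qquad\text{where }\theta=\frac{1.02}{50}.$$
The position is *admissible* if $c_j(E)\le2L$ for all $j$ and $\Psi\le10^{12}L^2$. Its *key* is $(z,C,a|_{\partial C})$.

In an admissible position $\lambda_j(z)\le2L$, so $\Lambda(z)^2\le2L\Lambda(z)+2\Psi$. Therefore
$$\Lambda(z)\le2\cdot10^6L.\tag{3}$$

**Lemma 4.5.** *The admissible positions have $2^{O(L)}$ distinct keys.*

*Proof.* There are $N^{O(1)}=2^{O(L)}$ nodes, so we may fix $z$. For $-1\le j<d$, let $F_j$ be the component of $H-\bigcup_{k>j}Y_k$ that contains $C$. Then $F_{-1}=C$, and $F_{d-1}$ is a component of $H$. For $j\ge0$, the set $F_j$ lies on the same side as $C$ of every later cut, so $E(F_j)\subseteq E_{z_{j+1},z}$.

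Since $y\le2h(y)$ for $y\le2L$, inequality (3) gives
$$\sum_{j=0}^{d-1}c_j(E(F_j))=O(L).\tag{4}$$
Call $j\ge0$ *active* if $Y_j\cap F_j\ne\emptyset$. By Lemma 4.3(b), an active $j$ has $\lambda_j(z)\ge h(1)=L^{0.05}$. By (3), there are only $O(L^{0.95})$ active indices.

To describe the key, first specify a vertex of $C$, the active indices and the sizes $|\tau_j|$. Also specify the integers $k_{j,t}=\lceil c_{t,a}(E(F_j))\rceil$, one for each active $j$ and $t\in\tau_j$, without naming $t$. There are $O(L)$ of these integers, and by (4) their sum is $O(L)$. So far there are $2^{O(L)}$ possibilities.

We now determine $F_j$ and $a|_{\partial F_j}$ for $j=d-1,\dots,-1$. They are known for $j=d-1$, and they do not change when we pass an inactive index. Suppose they are known for an active $j$, and let $t\in\tau_j$.

First we specify $Z_t\cap\partial F_j$. Since $\partial F_j\subseteq\bigcup_{k>j}Y_k$, Lemma 4.3(b) bounds its independent subsets by $2Ld$. So in the sweep of $z_j$, the intervals of $\partial F_j$ include at most $2Ld$ pairwise disjoint ones, and they can all be pierced by $2Ld$ points. By (S3), at most $2Ld\kappa$ of them are distinct. As $t$ varies, $Z_t\cap\partial F_j$ therefore takes at most $4Ld\kappa+1=L^{O(1)}$ values.

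This choice determines the view $\sigma_{t,a}$ on $\partial F_j$. By Lemma 4.3(c), there remain at most $2^{k_{j,t}}$ possibilities for the view on $F_j$.

After these choices for all $t\in\tau_j$, we know $Y_j\cap F_j$ and the values of $a$ on it. The set $F_{j-1}$ is the component of $F_j\setminus Y_j$ containing the specified vertex, and $\partial F_{j-1}\subseteq\partial F_j\cup(Y_j\cap F_j)$. So we know $F_{j-1}$ and $a|_{\partial F_{j-1}}$.

The total number of descriptions is $2^{O(L)}\cdot L^{O(L^{0.95})}=2^{O(L)}$. ◀

### 4.3 Constructing the circuit

Let $\mathcal M(C,a)$ be the set of members of $\mathcal M$ that agree with $a$ outside $C$. We consider pairs $(t,b)$, where $t$ is a threshold of the current node and $b:C\cap Z_t\to D$. An assignment *matches* $(t,b)$ if it extends $b$.

**Lemma 4.6.** *Given an admissible position at $z$, one can compute in time $2^{O(L)}$, using the oracle, a block and a set $\mathcal P$ of pairs with thresholds in this block such that:*

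*(a) Every member of $\mathcal M(C,a)$ matches a pair of $\mathcal P$, and every pair is matched by some member.*

*(b) Let $a'\in\mathcal M(C,a)$ match one or two given pairs of $\mathcal P$, and let $\tau$ be the set of their thresholds. Then every position with data $a',\tau_0,\dots,\tau_{d-1},\tau$ at one of the two children for this block is admissible.*

*Proof.* For a child $z'$ of $z$, put
$$\Psi'(z')=\sum_{u\succeq z'}\theta^{|z'u|}\sum_{j<k<d}\lambda_j(u)\lambda_k(u).$$
Since $\Psi\ge\theta\sum_{z'}\Psi'(z')$, the two children of some block have values summing to at most $\Psi/1.02$. We choose a block whose children $z^-,z^+$ satisfy
$$\Psi'(z^-)+\Psi'(z^+)\le\Psi/1.02+L^2.$$
The slack here and below allows us to use approximations. All quantities involved can be approximated to polynomially many bits in polynomial time.

For $t$ in this block and $a'\in\mathcal M(C,a)$, define, with costs taken in the sweep of $z$,
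$$\Delta(t,a')=\sum_{z'\in\{z^-,z^+\}}\ \sum_{u\succeq z'}\theta^{|z'u|}\,\Lambda(u)\,h\bigl(c_{t,a'}(E_{z',u})\bigr).$$
Both $\Delta(t,a')$ and $c_{t,a'}(E)$ depend only on the position and on the pair $(t,a'|_{C\cap Z_t})$. Among the pairs arising in this way, we let $\mathcal P$ contain all those with
$$c_{t,a'}(E)\le L/2\quad\text{and}\quad\Delta(t,a')\le2\cdot10^9L^2,\tag{5}$$
and only pairs that satisfy (5) with both bounds doubled.

To compute $\mathcal P$, fix $t$ and go through $V$ in order. Use the oracle to list the prefixes of the views $\sigma_{t,a'}$ with $a'\in\mathcal M(C,a)$. Keep all prefixes of weight at least $2^{-L}$ and none of weight below $2^{-L-1}$. No view of cost at most $L$ is lost. By Lemma 4.3(c), at most $2^{L+1}$ prefixes of each length are kept. Finally, test the complete views.

(a) Fix $a'\in\mathcal M(C,a)$ and let $t$ be uniform in the block. Passing from $T$ to a block multiplies expected costs by at most $50$. By Lemma 4.3(a) and (2), for $z'\in\{z^-,z^+\}$ and $|z'u|=i$,
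$$\mathbb E\,c_{t,a'}(E_{z',u})\le\tfrac L8\cdot1.1^{-i}.$$
In particular $\mathbb E\,c_{t,a'}(E)\le L/8$. Jensen's inequality gives
$$\mathbb E\,h\bigl(c_{t,a'}(E_{z',u})\bigr)\le L\cdot1.1^{-0.95i}.$$

By (1) and concavity, the sum of $\lambda_j$ over the children of a node $u$ is at most $100\cdot0.51^{0.95}\lambda_j(u)\le53\lambda_j(u)$. So the sum of $\Lambda$ over the nodes at distance $i$ below $z'$ is at most $53^i\Lambda(z')\le53^i\Lambda(z)$. Since $53\,\theta\cdot1.1^{-0.95}<0.99$, inequality (3) yields
$$\mathbb E\,\Delta(t,a')\le2L\Lambda(z)\sum_{i\ge0}0.99^i\le4\cdot10^8L^2.$$
By Markov's inequality, (5) fails with probability at most $1/4+1/5$. Hence $a'$ matches a pair of $\mathcal P$.

(b) For $j<d$ the set $Y_j$ avoids $C$, so replacing $a$ by $a'$ does not change $c_j$. The new cost satisfies $c_d(E)\le2L$. By subadditivity of $h$, the new potential at $z'$ is at most
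$$\Psi'(z')+\sum_{t\in\tau}\Delta(t,a')\le\Bigl(\frac{10^{12}}{1.02}+1+8\cdot10^9\Bigr)L^2<10^{12}L^2.\qquad◀$$

*Proof of Proposition 4.2.* Let $G(C,a)$ be the generating polynomial of the restrictions to $C$ of the members of $\mathcal M(C,a)$. By the exchange property, it depends only on $C$ and $a|_{\partial C}$. The desired polynomial is the product of $G(C,a)$ over the components $C$ of $H$, for any $a\in\mathcal M$. These correspond to admissible positions at the root.

Given an admissible position, compute $\mathcal P$ by Lemma 4.6. For $\alpha=(t,b)\in\mathcal P$, obtain from the oracle some $a'\in\mathcal M(C,a)$ matching $\alpha$, and put
$$\mathrm{Left}(\alpha)=\prod_{v\in C\cap Z_t}X_{v,b(v)}\prod_{C'\text{ left of }t}G(C',a'),\qquad\mathrm{Right}(\alpha)=\prod_{C'\text{ right of }t}G(C',a').$$
Here $C'$ ranges over the components of $C\setminus Z_t$.

Now let $\alpha'=(t',b')\in\mathcal P$ with $t'<t$. If no member of $\mathcal M(C,a)$ matches both $\alpha'$ and $\alpha$, put $\mathrm{Mid}(\alpha',\alpha)=0$. Otherwise take such a member $a''$ and put
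$$\mathrm{Mid}(\alpha',\alpha)=\prod_{v\in(C\cap Z_t)\setminus Z_{t'}}X_{v,b(v)}\prod_{C'}G(C',a''),$$
where $C'$ ranges over the components of $C\setminus(Z_{t'}\cup Z_t)$ that are right of $t'$ and left of $t$.

Each factor $G(C',\cdot)$ belongs to a position at a child for the chosen block. We use the right child for $\mathrm{Right}$, and the left child for $\mathrm{Left}$ and $\mathrm{Mid}$. These positions are admissible by Lemma 4.6(b), and we treat them recursively. In order of increasing thresholds, compute
$$\mathrm{First}(\alpha)=\mathrm{Left}(\alpha)-\sum_{\alpha':\,t'<t}\mathrm{First}(\alpha')\,\mathrm{Mid}(\alpha',\alpha).$$
We claim that
$$G(C,a)=\sum_{\alpha\in\mathcal P}\mathrm{First}(\alpha)\,\mathrm{Right}(\alpha).\tag{6}$$

Let $C_t$ be the set of vertices of $C$ that are not right of $t$. By the exchange property, $\mathrm{Left}(\alpha)$ generates the restrictions to $C_t$ of the members of $\mathcal M(C,a)$ that match $\alpha$. Such a restriction determines which pairs with threshold at most $t$ are matched, and at most one pair is matched per threshold. We show by induction that $\mathrm{First}(\alpha)$ generates those restrictions whose first matched pair is $\alpha$.

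Consider the restrictions that match $\alpha$ and whose first matched pair is an earlier $\alpha'$. Their parts on $C_{t'}$ are generated by $\mathrm{First}(\alpha')$, and their parts on $C_t\setminus C_{t'}$ by $\mathrm{Mid}(\alpha',\alpha)$. Any two such parts can be combined, by exchange along $Z_{t'}$. The combination still matches $\alpha$, because $C_{t'}\cap Z_t\subseteq Z_{t'}$. So the subtraction removes exactly the restrictions with an earlier matched pair, each once. This completes the induction.

By Lemma 4.6(a), every member of $\mathcal M(C,a)$ has a first matched pair. One more exchange, along $Z_t$, proves (6).

We store the output gate of each call under its key, and reuse it whenever the key occurs again. By Lemma 4.5, only $2^{O(L)}$ calls are executed. Each takes time $2^{O(L)}$ apart from its recursive calls, and $2^{O(L)}=N^{O(w\log(w+1))}$. ◀

### 4.4 Removing the oracle

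*Proof of Theorem 4.1.* Let $N=\max(2,\|\Phi\|)$. We may assume that all relations are nonempty.

A circuit for a set $\mathcal M$ counts the members extending any partial assignment. To do so, set the incompatible indeterminates to $0$ and all others to $1$, and evaluate modulo $|D|^{|V|}+1$. Fixing one variable at a time, we obtain an extension oracle for $\mathcal M$. By trying all tuples of one additional constraint, we also obtain an oracle for the members of $\mathcal M$ that satisfy it.

Proposition 4.2 therefore lets us *impose* an explicitly listed constraint on a clique: from a circuit for $\mathcal M$ we get a circuit for the restricted set. The size bound for the new circuit is independent of the old circuit, so this step can be repeated without blowup.

Order the variables as $v_1,\dots,v_n$. Let $\Phi_i$ be the instance obtained by projecting all relations to $\{v_1,\dots,v_i\}$. Let $\Phi_i'$ have the same hypergraph as $\Phi_i$, but with the relations projected to $\{v_1,\dots,v_{i-1}\}$ and $v_i$ allowed to take any value. Its relations have at most $N^2$ tuples, and its adaptive width is at most $w$.

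The generating polynomial for the solutions of $\Phi'_i$ is that for $\Phi_{i-1}$ times $\sum_{y\in D}X_{v_i,y}$. Imposing the constraints of $\Phi_i$ one by one gives a circuit for $\Phi_i$. Starting from the constant $1$, we obtain a circuit for the solutions of $\Phi$ within the claimed time. If there are no solutions, or if $S=\emptyset$, we are done.

Otherwise let $\Phi^\circ$ be the instance on $H^\circ$ whose relations are the projections of the $R_e$ to $S$, together with $D^2$ on each added pair. Construct a circuit for its solutions in the same way.

Let $Q_i$ be the set of restrictions to $S_i$ of solutions of $\Phi$. Every answer of $\Phi$ is a solution of $\Phi^\circ$. As $S_i$ is a clique of $H^\circ$, it has weight at most $w$ under every fractional independent set of $H^\circ$. Theorem 2.1 gives $|Q_i|\le N^{2w}$, and we can list $Q_i$ with the oracle for $\Phi$.

The answers of $\Phi$ are exactly the solutions of $\Phi^\circ$ that satisfy all the $Q_i$, since the components $V_i$ can be filled in independently. Impose the $Q_i$ one by one and evaluate the final circuit with all indeterminates set to $1$. ◀

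## 5 An optimal result for unbounded arity

In this section we show that Theorem 4.1 covers all tractable classes. We first relate the contract to quantified star size.

**Lemma 5.1.** *If $H$ has adaptive width $w$ and $S$-star size $\ell$, then*
$$\ell/2\le\operatorname{adw}(H^\circ)=O\bigl((\ell+1)w^2\log(w+1)\bigr).$$

*Proof.* Give weight $1/2$ to each vertex of an independent set of $H$ of size $\ell$ inside some $S_i$. This is a fractional independent set of $H^\circ$ supported on a clique, which proves the lower bound.

For the upper bound, let $\mu$ be a fractional independent set of $H^\circ$. Extended by zero, it is also one of $H$. Take a tree decomposition of $H$ with bags of weight at most $w$. The subtrees of the vertices of $S_i$ include at most $\ell$ pairwise disjoint ones, so $\ell$ nodes meet them all. Hence $\mu(S_i)\le\ell w$.

Let $W$ be the bound from Proposition 3.2, and put $B=W(1+2\ell w)$. We claim that for each $U\subseteq S$ there is a set $Y\subseteq S$ with $\mu(Y)\le B$ such that every component $K$ of $H^\circ-Y$ has $\mu(K\cap U)\le0.9\mu(U)$.

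We may assume $\mu(U)>0$ and, by continuity, that $\mu$ is rational. Move the weight of each vertex of $U$ to an edge of $H$ containing it, and take a balanced sweep of $H$. Let $Y_t$ be the union of $Z_t\cap S$ and all $S_i$ for which $V_i$ meets $Z_t$. Each component of $H^\circ-Y_t$ lies in a component of $H-Z_t$, so it satisfies the balance condition.

For uniform $t$ we have $\mathbb E\,\mu(Z_t)\le\sum_es(e)\mu(e)\le W$. The union of the intervals of $V_i$ is covered by the intervals of an induced path in $V_i$. So $Z_t$ meets $V_i$ with probability at most $2s(E(V_i))$. The sets $E(V_i)$ are disjoint, and thus $\mathbb E\,\mu(Y_t)\le B$. This proves the claim.

We now apply the standard construction of [19] to $H^\circ$, starting from its components. Given a connected set $C$ with $\mu(\partial C)\le10(B+1)$, take $Y$ for $U=\partial C$ and any $v\in C$. Create the bag $\partial C\cup((Y\cup\{v\})\cap C)$. Each component $C'$ of the rest of $C$ has
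$$\mu(\partial C')\le0.9\mu(\partial C)+B+1\le10(B+1),$$
so we can continue with it. All bags have weight at most $11(B+1)$. ◀

The next lemma uses the complementation idea behind the hardness of stars in [8]; see also [5, 7].

**Lemma 5.2.** *Suppose $H-S$ has $k$ components. The solutions of an instance $\Theta$ with hypergraph $H^\circ$ can be counted from the numbers of answers of $2^k$ instances with $S$-hypergraph $(H,S)$. Each of these can be constructed in time polynomial in $\|\Theta\|$ and the size of $H$.*

*Proof.* A *violation in $S_i$* is an assignment to two vertices of $S_i$ that violates the constraint on their added edge.

For $K\subseteq\{1,\dots,k\}$ we define an instance $\Phi_K$. The variables of $V_i$ range over the violations in $S_i$ if $i\in K$, and take a single dummy value otherwise. The relation of an edge $e$ imposes the constraint of $\Theta$ on $e\cap S$. If $e$ meets $V_i$ with $i\in K$, it also requires that all variables of $e\cap V_i$ name the same violation, and that the values on $e\cap S$ are compatible with this violation.

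Each $V_i$ is connected, and each vertex of $S_i$ is adjacent to it. So the answers of $\Phi_K$ are the assignments that satisfy the constraints on $H[S]$ and contain a violation in $S_i$ for every $i\in K$. If there are $n_K$ of them, then $\Theta$ has $\sum_K(-1)^{|K|}n_K$ solutions. ◀

**Theorem 5.3.** *Let $\mathcal G$ be a recursively enumerable class of $S$-hypergraphs, of arbitrary arity. If $\mathrm{FPT}\ne\mathrm{W}[1]$, then the following are equivalent:*

1. *#CQ on $\mathcal G$ is solvable in polynomial time.*
2. *#CQ on $\mathcal G$ is fixed parameter tractable.*
3. *$\mathcal G$ has bounded adaptive width and bounded $S$-star size.*

*Proof.* Clearly 1 implies 2. By Theorem 4.1 and Lemma 5.1, 3 implies 1, without any assumption.

Suppose 2 holds. Given a hypergraph that is the underlying hypergraph or the contract of a member of $\mathcal G$, we can find such a member by enumeration, in time depending only on the hypergraph. A Boolean instance on $H$ is decided by making $S$ free and counting answers. A Boolean instance on $H^\circ$ is decided by Lemma 5.2.

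So Boolean CQ is fixed parameter tractable on both classes of hypergraphs, and by Theorem 2.2 both have bounded adaptive width. Lemma 5.1 then bounds the $S$-star size. ◀

The cases $S=\emptyset$ and $S=V$ show that, under the same assumptions, Boolean CQ and quantifier-free counting are in polynomial time exactly for the hypergraph classes of bounded submodular width.

We finally turn to classes of queries. The *core* of a query is a minimal equivalent subquery with the same free variables. It is computable, and each of its endomorphisms that fixes $S$ pointwise is an automorphism [4, 5].

**Corollary 5.4.** *If $\mathrm{FPT}\ne\mathrm{W}[1]$, then #CQ on a recursively enumerable class of queries is fixed parameter tractable if and only if their cores have bounded adaptive width and bounded quantified star size.*

*Proof.* For sufficiency, compute the core and apply Theorem 4.1 and Lemma 5.1.

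For necessity, by Theorem 5.3 it suffices to reduce an arbitrary instance $\Phi$ on the $S$-hypergraph of a core $\varphi$ to instances with query $\varphi$. A query of the class with such a core can be found by enumeration. We use the argument of [5, 6], which does not depend on the arity.

Build a structure on $V\times D$ as follows. For each atom $P(v_1,\dots,v_r)$ of $\varphi$, with edge $e$, and each $a\in R_e$, put $((v_1,a(v_1)),\dots,(v_r,a(v_r)))$ into $P$. The first projection $\pi$ is a homomorphism to $\varphi$. The solutions $g$ with $\pi g=\mathrm{id}$ correspond to the solutions of $\Phi$.

For $U\subseteq S$, replace every element of $U\times D$ by $j$ copies. The number of answers is a polynomial in $j$ of degree at most $|S|$. Its coefficient of $j^{|S|}$ counts the original answers $b$ with $\pi b(S)\subseteq U$. By interpolation and inclusion–exclusion, we obtain the number of answers for which $\pi b$ permutes $S$. All of this takes fixed parameter time.

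If a solution $g$ extends such a $b$, then some power of $\pi g$ fixes $S$ pointwise. Hence $\pi g$ is an automorphism, and $g(\pi g)^{-1}$ corresponds to a solution of $\Phi$. The number we obtained is therefore the number of answers of $\Phi$ times the number of permutations of $S$ that extend to automorphisms of $\varphi$. The latter factor is computable from $\varphi$. ◀

## 6 Conclusion

Assuming $\mathrm{FPT}\ne\mathrm{W}[1]$, adaptive width and quantified star size determine exactly which restrictions on the $S$-hypergraph make counting tractable. Polynomial time and fixed parameter tractability coincide for these restrictions, whatever the arity.

Two questions remain open. The first concerns the exponent. Our constants are very large, and we do not know whether the factor $\log(w+1)$, which comes from region growing, can be removed. In particular, we do not settle whether counting is possible with exponent equal to the submodular width [3].

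The second concerns Corollary 5.4. Our algorithm runs in polynomial time once the core is given. We do not know whether the core can be found in polynomial time under the sole promise that it has bounded adaptive width.
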